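\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\ux}{\underline{x}}
\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}\newcommand{\bP}{\mathbb P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\sC}{\mathcal C}\newcommand{\sE}{\mathcal E}\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}\newcommand{\sK}{\mathcal K}\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}\newcommand{\sP}{\mathcal P}
\newcommand{\sT}{\mathcal T}\newcommand{\sY}{\mathcal Y}\newcommand{\sZ}{\mathcal Z}
\newcommand{\LL}{\mathsf L}
\newcommand{\IndCoh}{\mathsf{IndCoh}}\newcommand{\QCoh}{\mathsf{QCoh}}
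\newcommand{\Coh}{\mathsf{Coh}}\renewcommand{\mod}{\text{-}\mathsf{mod}}
\newcommand{\Gr}{\on{Gr}}\newcommand{\Nm}{\on{Nm}}\newcommand{\Res}{\on{Res}}
\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}\newcommand{\Pic}{\on{Pic}}\newcommand{\gr}{\on{gr}}
\newcommand{\LocSys}{\on{LocSys}}\newcommand{\colim}{\on{colim}}
\newcommand{\vac}{\mathrm{vac}}

\begin{document}

\title{Factorization and global theory for Tate's thesis in the de Rham setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a fixed point of a curve, Hilburn and Raskin identified $D$-modules on the loop space of the affine line with ind-coherent sheaves on a space of local systems with a flat section. We extend their theorem to an equivalence of algebraic $3d$ field theories. We define the spectral category for moving and colliding points and construct an equivalence of unital factorization categories, compatible with class field theory. On a projective curve, we prove that it matches theta series with $L$-sheaves, for every local $D$-module and with no bound on ramification.
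\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Let $X$ be a smooth curve over a field $k$ of characteristic zero, and let $\ux$ be a finite set of points of $X$. Write $\fL\bA^1$ for the space of functions on the punctured formal neighborhood of $\ux$. Write $\sY$ for the space of triples $(L,\nabla,s)$, where $(L,\nabla)$ is a rank one local system on that neighborhood and $\nabla s=0$.

Hilburn and Raskin \cite{HR} proved that $D^!(\fL\bA^1)\simeq\IndCoh^*(\sY)$ when $\ux$ is one fixed point. We define the right hand side when the points move and collide, and we prove:

\begin{thm}\label{t:local}
There is a canonical equivalence of unital factorization categories on $X$:
\[
\Delta:D^!(\fL\bA^1)\simeq\IndCoh^*(\sY).
\]
It is horizontal along the Ran space, and it intertwines the actions of $D^*(\fL\bG_m)$ and $\QCoh(\LocSys_{\bG_m})$ under factorizable local class field theory.
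\end{thm}

Now let $X$ be projective and geometrically connected, let $\ux$ be nonempty, and put $U=X\setminus\ux$. Let $\sM$ be a line bundle on $X$, trivialized on the formal neighborhood of $\ux$. Laurent expansion gives a map $e:\Gamma(U,\sM)\to\fL\bA^1$. For $M\in D^!(\fL\bA^1)$, set
\[
\Theta(M)=\Gamma_{dR}\big(\Gamma(U,\sM),e^!M\big),\qquad
\mathsf Z(M)=\Gamma_{dR}\big(\Gamma(U,\sM)\setminus0,e^!M\big).
\]
These are the analogues of Tate's sums of a translated test function over a global field and over its nonzero elements. Here $M$ replaces the test function and $\sM$ replaces the idele class. Excision gives an exact triangle $0^!\to\Theta\to\mathsf Z$.

On the spectral side, let $\sY(U)$ be the space of triples $(L,\nabla,s)$ on $U$, and let $r:\sY(U)\to\sY$ be restriction. Using the Deligne pairing $\langle\sM,L\rangle$, set
\[
\LL(\sG)=\Gamma\big(\sY(U),r^*\sG\otimes\langle\sM,L\rangle\big).
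\]
The precise definition is in \S\ref{ss:functionals}. Define $\LL_c$ by taking cohomology with supports in $\{s=0\}$, and $\LL^\circ$ by taking cohomology on the open complement. Both $0^!$ and $\LL^\circ$ send the vacuum object to a trivialized line.

\begin{thm}\label{t:global}
There is a unique isomorphism of exact triangles of functors on $D^!(\fL\bA^1)$,
\[
\big(0^!\to\Theta\to\mathsf Z\big)\simeq
\big(\LL^\circ\to\LL_c[1]\to\LL[1]\big)\circ\Delta,
\]
that respects these trivializations. This holds in families of pairs $(\ux,\sM)$. The isomorphism is compatible with enlarging $\ux$ and is horizontal in $\sM$.
\end{thm}

\begin{rem}
As $\sM$ varies, $\Theta(M)$ is a $D$-module on the space of line bundles with full level structure at $\ux$. The Deligne pairing is the kernel of global class field theory. So Theorem \ref{t:global} expresses $\Theta(M)$ as the transform of an explicit sheaf on the stack of local systems on $U$. The $D$-module $M$ need not be holonomic or equivariant.
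\end{rem}

\begin{rem}
The support condition cannot be dropped from the comparison with $\Theta$. For $\sM=\sO$ and $M$ the vacuum, $\Theta(M)$ is the Borel--Moore homology of $\bA^1$. By the theorem, $\LL(\Delta M)[1]$ is that of $\bG_m$.
\end{rem}

\subsection{Relation to $3d$ mirror symmetry}

In the formalism proposed in \cite[\S1.2]{HR}, an algebraic $3d$ field theory on $X$ is a unital factorization category together with a global functional that is insensitive to inserting vacua. Mirror symmetry predicts that the $A$-twisted theory of $\bA^1$ is equivalent to the $B$-twisted theory of $\bA^1/\bG_m$. The main theorem of \cite{HR} compares their categories at one point.

Theorems \ref{t:local} and \ref{t:global}, with $\sM=\sO$, give the equivalence of the whole theories. The spectral functional turns out to be $\LL_c[1]$. The loop group action and the dependence on $\sM$ give the corresponding local and global comparisons of boundary conditions for $\bG_m$-gauge theory. We prove nothing about the non-abelian mirror conjectures.

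\subsection{Related work}

The closest work is \cite{HR}. The truncations of $\sY$, their exact sequences, and the realization of Weyl algebras by Hecke modifications all come from there. We redo these constructions without coordinates, since the coordinates of \cite{HR} are unavailable where points collide. We use their calculation of an endomorphism algebra at one point as an input; it is stated as Theorem \ref{t:hr}. They defer the global theory to future work. A global application is mentioned in the abstract of the lecture \cite{Rtalk}, but we know of no written account.

Factorizable local class field theory is due to Campbell and Raskin \cite[Theorem 7.3.2]{CR}. Feng and Wang \cite{FW} proved the unramified global conjecture of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} for the Tate period. Their theorem is the counterpart, for the dual choice of direct images, of the vacuum case of Theorem \ref{t:global}. They also match two excision triangles, exchanging the open and closed pieces. Ballin and Niu \cite{BN} study the same mirror pair through vertex algebras, on a subcategory of $D^!(\fL\bA^1)$.

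\subsection{Outline of the paper}

In \S\ref{s:geometry} and \S\ref{s:coh} we construct $\IndCoh^*(\sY)$ in families. The main tool is a d\'evissage over the space of polar parts. In \S\ref{s:weyl} we construct the Weyl algebra actions. In \S\ref{s:local} we obtain $\Delta$ and show that its factorization structure is forced by a rigidity property of Weyl algebras. Class field theory is treated in \S\ref{s:cft}. We prove Theorem \ref{t:global} in \S\ref{s:global}, by degenerating connections to Higgs fields and reconstructing a $D$-module from its associated graded.

\subsection{Conventions}\label{ss:conventions}

We use DG categories and derived geometry as in \cite{GR}, including the coherent form of base change for quasi-coherent sheaves. Tensor products, $\Hom$ and $\Gamma$ are derived.

A \emph{base} is a scheme $S=\Spec R$, where $R$ is a smooth $k$-domain or a field containing $k$. We often use the following standard fact (cf.\ \cite{Ne}).
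\begin{itemize}
\item[$(*)$] A regular ring of finite dimension has a finite injective resolution whose terms are filtered unions of finite successive extensions of residue fields. In particular, a complex whose derived fibers all vanish is zero.
\end{itemize}

A \emph{unital factorization category} (cf.\ \cite{Rchiral}) assigns an $R$-linear category $\sC_{S,\ux}$ to a base $S$ and a finite set $\ux\subset X(S)$. It has $R$-linear \emph{structure functors}
\[
\bigotimes_j\big(\sC_{S_j,\ux_j}\otimes_{R_j}R\big)\to\sC_{S,\ux}
\]
for maps $S\to S_j$ such that the pullbacks of the $\ux_j$ lie in $\ux$ and have disjoint graphs for distinct $j$. These functors compose coherently, and they are equivalences when the pullbacks exhaust $\ux$. The empty family gives the vacuum object $\vac$.

Every structure functor is composed of base changes, an exterior product, and a \emph{unit functor} $\sC_{S,\ux}\to\sC_{S,\ux'}$ for $\ux\subset\ux'$. Since the powers $X^I$ are smooth, bases suffice as test schemes. Over other schemes the categories are defined by extension of scalars.

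\section{Geometry of the spectral side in families}\label{s:geometry}

\subsection{Overview}

Fix $(S,\ux)$ and put $E_0=\sum_{x\in\ux}x$. We introduce truncations of $\sY$ and show that they are flat over $S$, following \cite[\S2]{HR}.

\subsection{Divisors and symbols}

Let $O$ be the ring of functions on the formal completion of $X_S$ along $E_0$. Let $K=\bigcup_nO(nE_0)$, and let $\Omega\subset\Omega_K$ be the corresponding modules of relative $1$-forms. The same letters denote the associated schemes and indschemes over $S$. Thus $K=\fL\bA^1$ and $K^\times=\fL\bG_m$.

A \emph{divisor} over an affine $S$-scheme $S'$ means a relative Cartier divisor $F$ with $-nE_0\le F\le nE_0$ for some $n$. For fixed $n$, these form a finite flat $S$-scheme $T_n$, and
\[
\Gr:=K^\times/O^\times=\bigcup_nT_n.
\]
Locally on $S'$, a divisor has an equation in $K^\times$. After a finite flat cover, an effective divisor is a sum of sections. A divisor is \emph{standard} if it is an integral combination of elements of $\ux$.

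For effective $E$, put $\sO_E=O/O(-E)$ and $\omega_E=\Omega(E)/\Omega$. These are dual under the total residue. We write $\Nm_E$ for the norm of functions or line bundles. For units and line bundles, it extends multiplicatively to all divisors.

The Contou-Carr\`ere symbol $(-,-):K^\times\times K^\times\to\bG_m$ is bimultiplicative and skew-symmetric \cite{CC}, \cite[\S3]{BBE}. We normalize it so that
\begin{equation}\label{eq:cc}
(h,g)\Nm_H(g)=\Nm_G(h)
\end{equation}
when $g,h$ are equations of effective divisors $G,H$. If $\xi\in K$ lies in $O(-E_0)$ modulo a nilpotent ideal, then
\begin{equation}\label{eq:cc-exp}
(e^\xi,g)=\exp\Res(\xi\,d\log g).
\end{equation}

\subsection{Charts}

Let
\[
Y=\{(A,s)\in\Omega_K\times K\mid ds=As\},
\]
with $g\in K^\times$ acting by $(A,s)\mapsto(A+d\log g,gs)$. Set $\sY=Y/K^\times$ and $\sY_{\log}=Y/O^\times$. The latter classifies triples $(L,\nabla,s)$ with $L$ defined on the unpunctured neighborhood, where locally $\nabla=d-A$. A divisor $F$ acts on it by
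\[
t_F(L,\nabla,s)=(L(F),\nabla,s).
\]

For effective $E$, let $Z_E$ be the derived zero locus of
\[
\Omega(E)\times O\to\Omega(E),\qquad(A,s)\mapsto ds-As,
\]
and put $\sZ_E=Z_E/O^\times$. A \emph{chart} is a stack $t_F\sZ_E$ with $F$ and $E$ standard.

There is an embedding $t_F\sZ_E\subset t_{F'}\sZ_{E'}$ whenever $F'\le F$, $E\le E'$, and each point of $F-F'$ occurs in $E'$. The filtered colimit of the charts is $\sY_{\log}$. The charts with $E\ge E_0$ are cofinal.

\subsection{Flatness}

\begin{lem}\label{l:flat}
Let $E$ be an effective divisor over a classical affine $S$-scheme $S'$.
\begin{enumerate}
\item $Z_E$ is a classical scheme, flat over $S'$.
\item Let $y\le E$ be a section with equation $g_y$. Put $a=s(y)$, and let $b$ be the image of $A$ in the line $\Omega(E)/\Omega(E-y)$, locally trivialized. The ideals of $g_yZ_E$ and $Z_{E-y}$ in $\sO(Z_E)$ are $(a)$ and $(b)$, respectively. Moreover, $\on{Ann}(a)=(b)$ and $\on{Ann}(b)=(a)$.
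\end{enumerate}
\end{lem}

\begin{proof}
(1) Filter the Koszul complex of $Z_E$ by polynomial degree, giving the Koszul generators degree $2$. Its associated graded is the filtered colimit of the Koszul complexes of the multiplication maps
\[
\Omega(E)|_{nE_0}\times\sO_{nE_0}\to\Omega(E)|_{nE_0}.
\]
Over a field $\kappa$, multiplication in $\kappa[t]/t^m$ is a flat map $\bA^{2m}\to\bA^m$ \cite[\S2.6]{HR}. So the displayed maps are flat by the fibral criterion. The associated graded is therefore flat over $S'$ and concentrated in degree $0$. The same follows for the Koszul complex.

(2) Split the surjection $\Omega(E)\to\Omega(E)/\Omega(E-y)$. Let $Z'$ be the derived zero locus of the $\Omega(E-y)$-component of $ds-As$. The other component is $-ab$, so $Z_E$ is the derived locus $\{ab=0\}\subset Z'$.

The derived locus $\{b=0\}\subset Z'$ is $Z_{E-y}$. The derived locus $\{a=0\}$ is $g_yZ_E$: on writing $s=g_ys'$ and $A=A'+d\log g_y$, we get $ds-As=g_y(ds'-A's')$. All three loci are classical by (1). Hence
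\[
0\to k[a,b]/b\xrightarrow{a}k[a,b]/ab\to k[a,b]/a\to0
\]
pulls back to a short exact sequence on $Z'$. So does the sequence with $a$ and $b$ exchanged.
\end{proof}

By (2), $\sO(Z_E)/a$ and $\sO(Z_E)/b$ have periodic resolutions by free modules of rank one. Thus all embeddings between charts are pseudo-coherent.

\section{Coherent sheaves on $\sY$ in families}\label{s:coh}

\subsection{Overview}

The charts are generally not Noetherian. We first prove a d\'evissage statement that gives both generators and $t$-structures. We then define $\IndCoh^*(\sY)$ and its structure functors.

\subsection{Generators}

For a chart $\sZ$, let $\Coh(\sZ)\subset\QCoh(\sZ)$ consist of the bounded objects that are pseudo-coherent on an affine flat cover. Let $\IndCoh^*(\sZ)$ be its ind-completion.

By a \emph{bounded colimit} we mean a filtered colimit whose terms are uniformly bounded below. For coherent $\sF$, the functor $\Hom(\sF,-)$ commutes with bounded colimits. Indeed, this holds on each term of the \v Cech nerve of the cover, and the uniform bound allows totalization. Lazard's theorem and the regularity of $R$ then give
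\begin{equation}\label{eq:hom}
\Hom(\sF,\sG)\otimes_RN\simeq\Hom(\sF,\sG\otimes_RN)
\end{equation}
for $\sG$ and $N$ bounded below.

Now take $\sZ=\sZ_E$ with $E\ge E_0$ standard. The \emph{standard sheaves} on $\sZ$ are
\[
\sO_{t_H\sZ_{E'}}\otimes\Nm_F(L),
\]
where $F,H,E'$ are standard, $H\ge0$ and $0\le E'\le E$. They are coherent by Lemma \ref{l:flat}.

\begin{prop}\label{p:devissage}
Let $\sT\subset\QCoh(\sZ)^+$ be the smallest thick subcategory that contains the standard sheaves and is closed under bounded colimits. Then $\sT=\QCoh(\sZ)^+$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $P$ be the regular ring of functions on the vector bundle $\omega_E$ over $S$. The polar part of $A$ gives a map $\sZ\to\Spec P$. The category $\sT$ is stable under the twists $\Nm_F(L)$. By Lazard's theorem and regularity, it is also stable under tensoring with any $P$-module.

By $(*)$, it suffices to treat objects $\sG\otimes_P\kappa$, where $\kappa$ is a residue field of $P$. Such an object is the bounded colimit of its truncations. Its cohomology sheaves come from the classical fiber of $\sZ$ over $\Spec\kappa$. So it suffices to treat direct images of sheaves on that fiber.

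\emph{Step 2.} Let $y_i$ be the distinct $\kappa$-points underlying $\ux$, and write $E_\kappa=\sum n_iy_i$. The fiber is a product over $i$. Choose a coordinate $t$ at $y_i$. Since $d\log:1+t\kappa[[t]]\to\kappa[[t]]dt$ is an isomorphism of group schemes, the $i$th factor is
\[
\{s\in\kappa[[t]]\mid ds=A_is\}/\bG_m,
\]
where $A_i$ is the given polar part. If $A_i=m_i\,dt/t$ for an integer $m_i\ge0$, this is $t_{m_iy_i}\sZ_0\simeq\bA^1/\bG_m$. Otherwise it is $\mathbb B\bG_m$.

Every quasi-coherent sheaf on this product is a union of coherent ones. These have finite resolutions by sums of the line bundles $\Nm_F(L)$. So it suffices to treat the structure sheaf of the fiber.

\emph{Step 3.} Form the product of $t_{m_iy_i}\sZ_0$ at the points of the first kind and $t_{my_i}\sZ_{n_iy_i}$ at the others. Its structure sheaf is obtained from a standard sheaf by applying $-\otimes_R\kappa$, so it lies in $\sT$.

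Pass to the colimit as $m\to\infty$. Each factor of the second kind becomes the locus $\{s=0\}$, which is the product of its space of polar parts with $\mathbb B\bG_m$. A finite Koszul complex now cuts out the required fiber.
\end{proof}

Let $\Psi:\IndCoh^*(\sZ)\to\QCoh(\sZ)$ be the natural functor, and let $\Xi$ be its right adjoint.

\begin{cor}\label{c:gen}
\begin{enumerate}
\item The standard sheaves compactly generate $\IndCoh^*(\sZ)$.
\item $\IndCoh^*(\sZ)$ has a $t$-structure, compatible with filtered colimits, for which $\Psi$ is $t$-exact and an equivalence on bounded below objects.
\item A continuous $t$-exact functor between the categories $\QCoh$ of such charts, if it preserves coherence, induces a $t$-exact functor on $\IndCoh^*$.
\end{enumerate}
\end{cor}

\begin{proof}
The functor $\Xi$ is the identity on coherent objects and commutes with bounded colimits. By the proposition, it sends $\QCoh(\sZ)^+$ into the localizing subcategory generated by the standard sheaves. This gives (1).

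For the same reason, $\Psi\Xi\simeq\on{id}$ on $\QCoh(\sZ)^+$. Hence $\Psi^{-1}(\QCoh^{\le0})$ and $\Xi(\QCoh^{\ge0})$ form a $t$-structure, with truncation $\Xi\tau^{\ge0}\Psi$. This gives (2).

A functor as in (3) commutes with $\Psi$. It commutes with $\Xi$ on coherent objects, and hence on all bounded below objects.
\end{proof}

\begin{rem}\label{r:qcoh}
The line bundles $\Nm_F(L)$ compactly generate $\QCoh(\sZ)$. Over a field this holds because $\sZ$ is the quotient of an affine scheme by a split torus. In general, \eqref{eq:hom} and $(*)$ show that $\Gamma(\sZ,-)$ has cohomological dimension at most $\dim R$. It is therefore continuous, and generation can be checked on fibers. Consequently the action of perfect complexes on $\Coh(\sZ)$ extends to an action of $\QCoh(\sZ)$ on $\IndCoh^*(\sZ)$.
\end{rem}

\subsection{Definition of the category}\label{ss:def}

Let $\IndCoh^*(\sY_{\log})$ be the colimit of the categories $\IndCoh^*(\sZ)$ under direct images. On charts with $E\ge E_0$, these functors are $t$-exact and have continuous right adjoints. Such a filtered colimit inherits a $t$-structure for which the structural functors are $t$-exact \cite[Lemma 5.4.3]{Rwhit}.

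The reduced scheme of $T_n$ is a finite union of sections given by standard divisors. Since $S$ is regular and affine, the structure sheaves of these sections generate $\Coh(\Gr)$. They act on $\sY_{\log}$ by the translations $t_F$. So convolution preserves coherence, and $\IndCoh(\Gr)$ acts on $\IndCoh^*(\sY_{\log})$. We define
\[
\IndCoh^*(\sY)=R\mod\underset{\IndCoh(\Gr)}{\otimes}\IndCoh^*(\sY_{\log}).
\]
By Remark \ref{r:qcoh} and the projection formula, $\QCoh(\sY)$ acts on this category.

The monoidal category $\IndCoh(\Gr)$ is rigid, since it has invertible compact generators. Also, $R\mod$ is the category of modules over the algebra $\omega_{\Gr/S}$ in it. Hence the projection
\[
\pi_*:\IndCoh^*(\sY_{\log})\to\IndCoh^*(\sY)
\]
has a continuous monadic right adjoint, with monad $\colim_n(\omega_{T_n/S}\star-)$. In particular, at one point over a field we recover the category of \cite[\S4]{HR}.

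Each $\omega_{T_n/S}$ is flat over $R$, so the monad is $t$-exact by Corollary \ref{c:gen}(3). Thus $\IndCoh^*(\sY)$ has a $t$-structure for which $\pi_*$ is $t$-exact.

An object of its heart is a discrete $\sO(Y)$-module $\sG$ with a compatible representation $\rho$ of $K^\times$. Compatibility means
\begin{equation}\label{eq:equiv}
\varphi(A,s)\,\rho(g)=\rho(g)\,\varphi(A+d\log g,gs),\qquad\varphi\in\sO(Y).
\end{equation}
On hearts, $\pi_*$ is induction from $O^\times$ to $K^\times$. This description persists after any flat extension of scalars.

\subsection{Structure functors}\label{ss:structure}

Pullback along a map of bases preserves coherence, because the bases are regular. So does the exterior product for sets with disjoint graphs. On the categories $\IndCoh^*(\sZ)$ with $E\ge E_0$, the resulting structure functors are fully faithful by \eqref{eq:hom}, applied twice in the case of a product. They are essentially surjective by Corollary \ref{c:gen}(1). The same reasoning applies to $\IndCoh(\Gr)$. We obtain base change and product equivalences for $\IndCoh^*(\sY)$.

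For $\ux\subset\ux'$, consider the $\Gr_{\ux}$-equivariant correspondence
\[
\sY_{\log,\ux}\leftarrow\sY_{\log,\ux\subset\ux'}\to\sY_{\log,\ux'}.
\]
Its middle term classifies triples on the formal neighborhood of $\ux'$ in which $\nabla$ and $s$ have poles only along $\ux$.

The derived preimage of $t_F\sZ_E$ under the left map is the chart for $\ux'$ with the same indices. Indeed, an embedding of charts imposes conditions with values in quotients $\Omega(E')/\Omega(E)$, $L(F')/L(F)$ and $L\Omega(F')/L\Omega(F)$. For divisors supported on $\ux$, these quotients are the same on the two neighborhoods.

So $*$-pullback followed by direct image sends standard sheaves to standard sheaves. It preserves coherence by Corollary \ref{c:gen}(1). Passing to coinvariants gives the unit functor. The coherence of all these functors will follow from \S\ref{ss:fact}.

\section{Weyl algebras on the spectral side}\label{s:weyl}

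\subsection{Overview}

We give a coordinate-free form of \cite[\S5]{HR}, with a twist by the Contou-Carr\`ere symbol. For use in \S\ref{s:cft}, we allow a flat extension of scalars and arbitrary divisors throughout this section.

\subsection{Generators and relations}

For divisors $F$ and $E\ge0$, put
\[
V_{F,E}=O(F)/O(F-E),\qquad
\sF_{F,E}=\pi_*\big(\sO_{\sZ_E}\otimes\Nm_F(L)\big).
\]
Write $V=V_{F,E}$. Let $W(V)$ be the algebra of relative differential operators on this vector bundle. Its generators are the linear functions $\gamma_\eta$, for $\eta\in V^\vee$, and the constant vector fields $\beta_w$, for $w\in V$. They satisfy $[\beta_w,\gamma_\eta]=\eta(w)$.

Locally choose a generator $f$ of $O(F)$. For $\sG$ in the heart, set
\[
\rho_f(g)=(f,g)^{-1}\rho(g).
\]
We say that a vector is \emph{supported} on a closed subscheme if its ideal kills the vector. By adjunction and \eqref{eq:cc},
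\[
\sG^{F,E}:=H^0\Hom(\sF_{F,E},\sG)
\]
is the module of vectors supported on $Z_E$ and fixed by $\rho_f(O^\times)$.

Let $\tau$ be the tautological point of $E$, and let $g_\tau$ be a local equation of its graph. Write $A(\tau)$ for the polar part of $A$, an $\omega_E$-valued function on $Z_E$. Define
\begin{equation}\label{eq:ops}
\begin{aligned}
\gamma(\tau)&=f\,\rho_f(g_\tau):&\sG^{F,E}&\to\sG^{F,E}\otimes V,\\
\beta(\tau)&=f^{-1}\rho_f(g_\tau)^{-1}A(\tau):&\sG^{F,E}&\to\sG^{F,E}\otimes V^\vee.
\end{aligned}
\end{equation}
Here $f$ and $f^{-1}$ identify $\sO_E$ with $V$ and $\omega_E$ with $V^\vee$.

\begin{prop}\label{p:weyl}
These operators are well defined. Their components make $\sG^{F,E}$ a left $W(V)$-module, naturally in $\sG$, and
\begin{equation}\label{eq:moment}
\gamma(\tau)\beta(\tau)=A(\tau).
\end{equation}
\end{prop}

\begin{proof}
Replacing $f$ by $uf$ divides $\rho_f(g_\tau)$ by $u(\tau)$, so the operators do not depend on $f$. Replacing $\rho$ by $\rho_f$, we may take $f=1$.

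Let $v\in\sG^{F,E}$. The vector $\rho(g_\tau)v$ is supported on $g_\tau Z_E\subset Z_E$. The equation $ds=As$ gives $s(\tau)A(\tau)=0$. So $A(\tau)v$ is supported on $g_\tau Z_E$ by Lemma \ref{l:flat}, and $\beta(\tau)v$ is supported on $Z_E$. Both $v$ and $A(\tau)v$ are $O^\times$-invariant. Hence their translates are invariant and do not depend on the choice of $g_\tau$.

Equation \eqref{eq:moment} and the commutation of the $\gamma$'s are immediate. For the other relations, let $\sigma$ be a second point of $E$. Let $c(\sigma,\tau)\in\sO_E\otimes\omega_E$ be the polar part of $d\log g_\sigma$. Since $\Res(w\,d\log g_\sigma)=w(\sigma)$, this is the identity tensor. In particular, the ideal of the diagonal kills it. By \eqref{eq:equiv},
\[
[\beta(\tau),\gamma(\sigma)]v=c(\sigma,\tau)\rho(g_\tau^{-1}g_\sigma)v=c(\sigma,\tau)v.
\]
This is the Weyl relation. Similarly,
\[
\beta(\sigma)\beta(\tau)v=\rho(g_\sigma g_\tau)^{-1}\big(A(\sigma)A(\tau)-c(\tau,\sigma)A(\tau)\big)v.
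\]
The tensor $c(\tau,\sigma)A(\tau)$ is the symmetric form $(w,w')\mapsto\Res(ww'A)$. So the $\beta$'s commute.
\end{proof}

Since $\sF_{F,E}$ lies in the heart, Yoneda's lemma gives a map of DG algebras
\begin{equation}\label{eq:action}
W(V_{F,E})^{op}\to\End(\sF_{F,E}).
\end{equation}

\begin{rem}\label{r:geom}
Put $\sE=\sO_{\sZ_E}\otimes\Nm_F(L)$. The operators $\gamma$ and $\beta$ are the images under $\pi_*$ of maps of sheaves $\sE\to V\star\sE$ and $\sE\to V^\vee\star\sE$. Here $V$ and $V^\vee$ are sheaves on $E$, embedded in $\Gr$ by $\tau\mapsto\tau$ and $\tau\mapsto-\tau$, respectively.

The first map is pullback of sections along $t_\tau:E\times\sZ_E\to\sZ_E$. By \eqref{eq:cc}, the identification $\Nm_F(\sO(\tau))\simeq\sO(F)|_\tau$ implicit in \eqref{eq:ops} is the symmetry of the Deligne pairing, which matches the canonical sections for effective $F$. The second map is multiplication by $A(\tau)$ followed by the inverse modification.
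\end{rem}

\subsection{Changing the divisors}

For $0\le H\le E$, there are a projection and an inclusion
\[
p:V_{F,E}\to V_{F,E-H},\qquad i:V_{F-H,E-H}\to V_{F,E}.
\]
Restriction of functions and multiplication by $n_H:=\Nm_H(s)$ give maps
\begin{equation}\label{eq:transition}
\sF_{F,E}\to\sF_{F,E-H},\qquad\sF_{F-H,E-H}\to\sF_{F,E}.
\end{equation}
The second is well defined because $s$, and hence its determinant $n_H$, kills the image of $A$ in $\Omega(E)/\Omega(E-H)$. Both kinds of maps are transitive in $H$, and they commute with each other.

\begin{prop}\label{p:transition}
The first map identifies $\sF_{F,E-H}$ with the derived coinvariants of $\sF_{F,E}$ for the $\beta_w$ with $w\in\ker p$. The second identifies $\sF_{F-H,E-H}$ with the derived invariants for the $\gamma_\eta$ with $\eta\in\ker i^\vee$. Both identifications respect the remaining Weyl algebra actions.
\end{prop}

\begin{proof}
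The first map induces the inclusion $\sG^{F,E-H}\subset\sG^{F,E}$. On this submodule, \eqref{eq:ops} shows that $p\gamma$ is the smaller operator $\gamma$, and that $\beta$ is $p^\vee$ of the smaller operator $\beta$.

The second induces $n_H:\sG^{F,E}\to\sG^{F-H,E-H}$. Let $h$ be an equation of $H$. On vectors supported on $Z_E$, equations \eqref{eq:equiv} and \eqref{eq:cc} give
\[
n_H\rho_f(g_\tau)=\Nm_H(g_\tau)(h,g_\tau)\rho_{hf}(g_\tau)n_H=h(\tau)\rho_{hf}(g_\tau)n_H.
\]
Applied to $v$, this says $n_H\gamma v=i\gamma n_Hv$. Applied to $\rho_f(g_\tau)^{-1}A(\tau)v$, it says $i^\vee n_H\beta v=\beta n_Hv$. Thus both maps have the required equivariance.

To check that they induce isomorphisms, pass to a finite flat cover and argue by induction on $\deg H$. We may then assume that $H=y$ is a section and that $f=1$. Identify the modules induced from $\sO(Z_E)$ and $\sO(g_yZ_E)$ using $\rho(g_y)$. The relevant components of $\beta$ and $\gamma$ are then induced from
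\[
\sO(g_yZ_E)\xrightarrow{b}\sO(Z_E)\quad\text{and}\quad\sO(Z_E)\to\sO(g_yZ_E).
\]
By Lemma \ref{l:flat}, the first map is injective with cokernel $\sO(Z_{E-y})$. The second is surjective, and multiplication by $a=n_y$ identifies its kernel with $\sO(Z_{E-y})$. Since induction is exact, we are done.
\end{proof}

\section{The factorizable equivalence}\label{s:local}

\subsection{Overview}

We prove Theorem \ref{t:local}, apart from its assertion about class field theory.

\subsection{Construction of the functor}

We identify relative $D$-modules on $V$ with left $W(V)$-modules, so that $!$-pullback is pullback of $\sO$-modules. By definition \cite{Rdmod},
\[
D^!(\fL\bA^1)=\underset{F,E}{\colim}\ W(V_{F,E})\mod.
\]
The colimit is filtered and runs over standard divisors. Its transition functors $p^!$ and $i_*$ are fully faithful and preserve compact objects. The vacuum is the object $R\in W(V_{0,0})\mod$.

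A continuous $R$-linear functor out of $W(V)\mod$ is an object with a right $W(V)$-action. Precomposition with $p^!$ takes derived coinvariants for $\ker p$. Precomposition with $i_*$, the left adjoint of $i^!$, takes derived invariants for $\ker i^\vee$.

Proposition \ref{p:transition} therefore identifies the functors defined by the $\sF_{F,E}$ under all transition functors. Each identification realizes a smaller $\sF$ as a subquotient of a larger one. The cocycle condition holds because the maps \eqref{eq:transition} are transitive and commute. No higher coherence is needed, since the objects lie in the heart. We obtain
\[
\Delta:D^!(\fL\bA^1)\to\IndCoh^*(\sY),\qquad W(V_{F,E})\mapsto\sF_{F,E}.
\]

We now use the following result.

\begin{thm}[{Hilburn--Raskin \cite[\S7.1]{HR}}]\label{t:hr}
Let $R$ be a field of characteristic zero and let $\ux=\{x\}$. Then \eqref{eq:action} is an isomorphism for $F=0$ and $E=nx$, for every $n\ge0$.
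\end{thm}

By Remark \ref{r:geom}, our generators in this case are, up to signs, the operators $\varphi_\omega$ and $\xi_f$ of \cite[\S\S5.3--5.4]{HR}. Signs do not affect the assertion, since they do not change the image and the Weyl algebra is simple.

\begin{prop}
The functor $\Delta$ is an equivalence for every $(S,\ux)$.
\end{prop}

\begin{proof}
By \S\ref{ss:structure}, the map \eqref{eq:action} commutes with passage to residue fields of $R$. Over a field, twisting $\rho$ by $(f,-)$ reduces us to $F=0$. The product equivalence then expresses \eqref{eq:action} as a tensor product of maps as in Theorem \ref{t:hr}. By $(*)$, it is an isomorphism over $R$.

Each $\sF_{F,E}$ is compact, so $\Delta$ is fully faithful on each $W(V_{F,E})\mod$. Any two of the compact generators $W(V_{F,E})$ lie in a common term of the colimit. So $\Delta$ is fully faithful.

Finally, $\pi_*t_{H*}\simeq\pi_*$. Hence $\pi_*$ sends every standard sheaf to some $\sF_{F,E}$, up to a line bundle on $S$. These objects generate by Corollary \ref{c:gen}.
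\end{proof}

\subsection{Rigidity and factorization}\label{ss:fact}

\begin{lem}\label{l:rigid}
Let $R'$ be a classical $R$-algebra. Let $\Phi$ be a continuous, fully faithful $R'$-linear functor out of $W(V_{F,E})\mod\otimes_RR'$ or $D^!(\fL\bA^1)\otimes_RR'$. Then $\End(\Phi)=R'$.
\end{lem}

\begin{proof}
In the first case, $\End(\Phi)$ is the Hochschild cohomology of a Weyl algebra over $R'$. The Koszul resolution identifies it with the relative de Rham complex of $V\oplus V^\vee$. This is $R'$ in characteristic zero. The second case follows by passing to the limit.
\end{proof}

The structure functors on the automorphic side are fully faithful. They send $\boxtimes_jW(V_{F_j,E_j})$ to $W(V_{F,E})$, where $F=\sum F_j$ and $E=\sum E_j$. By \S\ref{ss:structure}, the spectral structure functors send $\boxtimes_j\sF_{F_j,E_j}$ to $\sF_{F,E}$.

The latter identifications respect $\beta$, $\gamma$ and the maps \eqref{eq:transition}. Indeed, by Remark \ref{r:geom}, all of these come from maps of sheaves defined by modification at $\tau\in E$, by $A(\tau)$, and by $\Nm_H(s)$. These operations commute with the pullbacks of \S\ref{ss:structure} and decompose over disjoint sets of points. Thus $\Delta$ intertwines the structure functors up to isomorphism.

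Now regard each category as pointed by its vacuum. By Lemma \ref{l:rigid}, an endomorphism of one of our fully faithful functors is determined by its value on $\vac$, whose endomorphism complex is $R$. So the spaces of \emph{pointed} fully faithful functors between these categories are discrete. Moreover, any isomorphism between two such functors can be rescaled uniquely to a pointed one.

Consequently, a diagram of these functors that commutes up to isomorphism has a unique coherent pointed structure. The spectral structure functors therefore define a unital factorization category in a unique way, and $\Delta$ is an equivalence of such categories.

The connections are encoded in the unital structure (cf.\ \cite{Tao}). Let $\ux,\ux'$ be the two universal tuples over an infinitesimal neighborhood of the diagonal in $X^I\times X^I$. The unit functors
\[
\sC_{\ux}\to\sC_{\ux\cup\ux'}\leftarrow\sC_{\ux'}
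\]
are equivalences on the automorphic side, because the three formal neighborhoods coincide. Hence they are equivalences on the spectral side as well. The resulting identifications $\sC_{\ux}\simeq\sC_{\ux'}$ are the connections, and larger unions supply their coherences. So $\Delta$ is horizontal.

\section{Factorizable class field theory}\label{s:cft}

\subsection{Formulation}

Recall that $\LocSys_{\bG_m}=\Omega_K/K^\times$. For $g\in K^\times(S')$, the character $(g,-)$ defines a line bundle $\sP_g$ on its base change to $S'$. Tensoring with $\sP_g$ replaces $\rho$ by $(g,-)\rho$.

For standard $E\ge E_0$, let $\widehat\sK_E$ be the formal completion of $K^\times$ along $1+O(-E)$. Then $K^\times/\widehat\sK_E$ is the relative de Rham prestack of $K^\times/(1+O(-E))$. For $g=e^\xi\in\widehat\sK_E$, equation \eqref{eq:cc-exp} shows that $\exp\Res(\xi A)$ trivializes $\sP_g$ on the locus where $A\in\Omega(E)$ modulo nilpotents. The object $\sF_{F,E}$ lives on this locus.

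These data form the kernel of the class field theory functor
\[
D^*(\fL\bG_m)\to\QCoh(\LocSys_{\bG_m}),
\]
with its sign fixed by \eqref{eq:cc}; see \cite[\S6]{HR} and \cite[\S7]{CR}. We use only this description of the kernel. The next result completes the proof of Theorem \ref{t:local}.

\begin{prop}\label{p:cft}
The equivalence $\Delta$ is $D^*(\fL\bG_m)$-linear, compatibly with the structure functors.
\end{prop}

For a unit functor attached to $\ux\subset\ux'$, compatibility refers as usual to the group of loops that are regular and invertible away from $\ux$.

\subsection{Proof of Proposition \ref{p:cft}}

\emph{Step 1.} On $W(V_{F,E})\mod$, the two coactions to be compared are the $\widehat\sK_E$-equivariant families of functors
\[
g\mapsto\Delta\circ g_*,\qquad g\mapsto\sP_g\otimes\Delta.
\]
By Lemma \ref{l:rigid}, their members have discrete automorphism groups. So it suffices to give isomorphisms $\alpha_g$ between them that are natural in $S'$, multiplicative in $g$, and compatible as $(F,E)$ varies, and that match the two trivializations for $g\in\widehat\sK_E$.

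Both $K^\times$ and $\widehat\sK_E$ are filtered unions of flat affine $S$-schemes. We may therefore take $S'$ flat over $S$, and \S\ref{s:weyl} applies to all divisors over $S'$.

\emph{Step 2.} Define $F'$ by $O(F')=gO(F)$. The representation $\rho_{gf}$ on $\sP_g\otimes\sG$ equals the representation $\rho_f$ on $\sG$. Hence
\[
(\sP_g\otimes\sG)^{F',E}=\sG^{F,E}.
\]
By \eqref{eq:ops}, this equality respects the Weyl actions under $g:V_{F,E}\simeq V_{F',E}$. It also respects \eqref{eq:transition}. We obtain $\sF_{F',E}\simeq\sP_g\otimes\sF_{F,E}$, and thus $\alpha_g$.

These isomorphisms match the generating vectors. Therefore they are natural and multiplicative. They also commute with the structure functors. For products, this uses that the symbol is multiplicative over disjoint sets. For unit functors, it uses that the symbols for $\ux$ and $\ux'$ agree on loops that are regular and invertible away from $\ux$.

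\emph{Step 3.} It remains to compare the trivializations. We may assume $0\le F\le E$, so that $W(V_{F,E})\mod$ contains the vacuum. By Lemma \ref{l:rigid}, the trivializations differ by a character $\chi:\widehat\sK_E\to\bG_m$.

If $g=e^\xi$ lies in $O^\times$, both trivializations fix the generator of the vacuum. On the spectral side this is because $\xi A$ is regular on $Z_0$. So $\chi$ factors through the formal completion of $K/O$ at zero. By residue duality,
\[
\chi(e^\xi)=\exp\Res(\xi\nu)\quad\text{for some }\nu\in\Omega.
\]

The formation of $\nu$ commutes with change of base, and $R$ is reduced. To show $\nu=0$, we may therefore assume that $R$ is a field and $O=\prod_iR[[t_i]]$. Every construction above depends only on the topological algebra $O$ and its divisors. Hence $\nu$ is invariant under $t_i\mapsto2t_i$. A regular $1$-form with this invariance is zero. \qed

\section{Proof of the global theorem}\label{s:global}

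\subsection{The spectral functionals}\label{ss:functionals}

Let $X$ be projective and geometrically connected, of genus $\mathsf g$, and let $\ux\ne\emptyset$. We allow $\sM$ to be defined over any classical affine $S$-scheme $S'=\Spec R'$, and we may assume that its degree is constant. From now on, spaces and Weyl algebras are taken over $S'$, and our functionals take values in $R'\mod$.

Let $\sY_{\log}(X)$ be the derived prestack of triples with $L$ defined on $X$ and $\nabla,s$ defined on $U$. Its quotient by $\Gr$ is $\sY(U)$. The restriction map $r:\sY_{\log}(X)\to\sY_{\log}$ is $\Gr$-equivariant.

As in \S\ref{ss:structure}, the preimage $\sZ_E(X)=r^{-1}(\sZ_E)$ classifies connections with poles bounded by $E$, together with a point of
\[
C=\Gamma\big(X,L\xrightarrow{\nabla}L\otimes\Omega_X(E)\big).
\]
So it is the relative spectrum of $\Sym(C^\vee)$ over the derived stack of such connections. Its part $\sZ_E^\ell(X)$ where $\deg L=\ell$ is affine over a $\bG_m$-gerbe on $\Pic^\ell$. Sections on this part therefore commute with colimits and base change.

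The Deligne pairing \cite{De} is biadditive and symmetric, and $\langle\sO(F),L\rangle=\Nm_F(L)$. So the trivialization of $\sM$ makes $\langle\sM,L\rangle$ a $\Gr$-equivariant line bundle. For $\sG$ coherent on a chart $\sZ$, set
\[
\LL(\pi_*\sG)=\bigoplus_\ell\Gamma\big(r^{-1}(\sZ)^\ell,r^*\sG\otimes\langle\sM,L\rangle\big).
\]
By base change, the right hand side is compatible with enlarging the chart and with convolution by $\Coh(\Gr)$. It therefore defines a continuous functor $\LL$ on $\IndCoh^*(\sY)$.

Define $\LL^\circ$ in the same way on the open locus where $s$ is nonzero on each geometric fiber. Let $\LL_c$ be the fiber of $\LL\to\LL^\circ$. By base change again, these functors are compatible with the unit functors. We have
\begin{equation}\label{eq:L}
\LL(\sF_{F,E})=\bigoplus_\ell\Gamma\big(\sZ_E^\ell(X),\langle\sM(F),L\rangle\big).
\end{equation}
For $E=0$, the open locus is the single point $(\sO,d,1)$. This gives the trivialization $\LL^\circ(\vac)=R'$.

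\subsection{Reduction to Weyl modules}\label{ss:reduction}

Put $\sN=\sM(F)$ and $m=\deg\sN$. We use the cofinal family of standard divisors satisfying
\[
0\le F\le E,\qquad m\ge2\mathsf g+2,\qquad\deg E>m.
\]
Write $V=V_{F,E}=\sN|_E$, $W=W(V)$ and $\sF=\sF_{F,E}$. Then
\[
Q=H^0(X,\sN)\subset V,\qquad Q^\perp=H^0(X,\Omega_X(E)\otimes\sN^{-1})\subset V^\vee
\]
are subbundles, and each is the annihilator of the other. The rank of $Q$ is $q=m+1-\mathsf g\ge3$.

A functional on $W\mod$ is the same as a complex of right $W$-modules. Put
\[
\delta_Q=\det Q^\vee\otimes W/(\beta_QW+\gamma_{Q^\perp}W),\qquad\delta_0=W/\gamma_{V^\vee}W.
\]
On $W\mod$, the functional $\Theta$ is $!$-restriction to $Q$ followed by de Rham cohomology. So $0^!\to\Theta$ is given by the canonical map $\delta_0\to\delta_Q[q]$. Kashiwara's lemma and the Poincar\'e lemma give
\begin{equation}\label{eq:ext}
\End_W(\delta_0)=\End_W(\delta_Q)=\Hom_W(\delta_0,\delta_Q[q])=R'.
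\end{equation}
The canonical map generates the last complex. Our main task is to prove:

\begin{prop}\label{p:arrow}
The connecting map $\LL^\circ(\sF)\to\LL_c(\sF)[1]$ is isomorphic to $\delta_0\to\delta_Q[q]$, as a map of complexes of right $W$-modules.
\end{prop}

By Remark \ref{r:geom}, $\gamma(\tau)$ acts on \eqref{eq:L} by pullback along $t_\tau$. By \eqref{eq:moment} and the residue theorem, the Euler operator $\Res(\gamma(\tau)\beta(\tau))$ acts on the $\ell$th summand by $\ell$. Thus, on cohomology, $\gamma$ lowers $\ell$ by one and $\beta$ raises it by one. The same holds for $\LL^\circ$.

\subsection{Degeneration to Higgs fields}

Let $\bP$ be the bundle of lines in $Q$. Let $(\phi,\psi)$ be the tautological point of $Q\times Q^\perp$.

\begin{lem}\label{l:higgs}
Each summand $\LL(\sF)_\ell$ has an exhaustive increasing filtration, indexed by $j\ge0$, with
\[
\gr_j\LL(\sF)_\ell\simeq
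\Gamma\big(\bP,\sO(j-\ell-q)\big)\otimes\Sym^j\big((Q^\perp)^\vee\big)\otimes\det Q^\vee[q-1].
\]
The operators $\gamma(\tau)$ and $A(\tau)$ have filtration degrees $0$ and $1$. Their symbols are multiplication by $\phi(\tau)$ and by $\phi(\tau)\psi(\tau)$.
\end{lem}

\begin{proof}
\emph{Step 1.} Replace connections by $\hbar$-connections in \eqref{eq:L}. Scaling $(\hbar,\nabla)$ makes the result a nonnegatively graded complex of $R'[\hbar]$-modules. This is the Rees construction of the filtration. Pullback along $t_\tau$ and multiplication by the polar part extend to this family, with weights $0$ and $1$.

At $\hbar=0$, the connection becomes multiplication by $-\theta$ for a form $\theta\in B:=H^0(X,\Omega_X(E))$. Scalar automorphisms of $L$ act on $\langle\sN,L\rangle$ with weight $m$. Hence
\[
\gr\LL(\sF)_\ell=\Gamma\big(\Pic^\ell\times B,\Sym^m(C^\vee)\otimes\langle\sN,L\rangle\big).
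\]

\emph{Step 2.} Let $\Sigma$ be the universal divisor over the symmetric power $X^{(m)}$. Let $\sE$ be the rank $m$ bundle with fibers $H^0(\Omega_X(E)|_\Sigma)$. The K\"unneth formula on $X^m$, followed by $S_m$-invariants, gives
\[
\Sym^mC=\Gamma\big(X^{(m)},\Nm_\Sigma(L)\otimes\Lambda^\bullet\sE\big),
\]
with differential $-\theta|_\Sigma\wedge(-)$. To identify the terms, work locally on $X^{(m)}$ and identify $\Omega_X(E)$ with $\Omega_X$ near $\Sigma$. The claim is then that invariant forms on $X^m$ are forms on $X^{(m)}$, which is Solomon's theorem \cite{So}.

Since $\deg E>m$, the evaluation map $B\otimes\sO\to\sE$ is surjective. The dual Koszul complex therefore resolves the subbundle $B'\subset B\times X^{(m)}$ with fibers $H^0(\Omega_X(E-\Sigma))$. By Serre duality,
\[
\gr\LL(\sF)_\ell=
\Gamma\big(\Pic^\ell\times B',\langle\sN(-\Sigma),L\rangle\otimes\Omega^m_{X^{(m)}}\big)[m].
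\]
The filtration degree is the polynomial degree along the fibers of $B'$.

\emph{Step 3.} The map $X^{(m)}\to\Pic^0$ sending $\Sigma$ to $\sN(-\Sigma)$ is smooth, with zero fiber $\bP$. Up to a twist from $X^{(m)}$, the bundle $\langle\sN(-\Sigma),L\rangle$ is the pullback of the Poincar\'e bundle along this map. The direct image of the Poincar\'e bundle is a line at the origin, placed in degree $\mathsf g$ \cite[\S13]{Mu}. So the direct image of our bundle along $\Pic^\ell$ is a line bundle on $\bP$ in degree $\mathsf g$.

Over $\bP$ we have $\sN(-\Sigma)=\sO_\bP(-1)$, and therefore $\langle\sN(-\Sigma),L\rangle=\sO_\bP(-\ell)$. Base change for top cohomology identifies the direct image with
\[
\sO_\bP(-\ell)\otimes\lambda[-\mathsf g],\qquad
\lambda=H^{\mathsf g}(\Pic^\ell,\sO)=\det H^1(X,\sO).
\]
We also have
\[
\Omega^m_{X^{(m)}}|_\bP=\sO_\bP(-q)\otimes\det Q^\vee\otimes\lambda^{-1},\qquad
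B'|_\bP=Q^\perp\otimes\sO_\bP(-1).
\]
Since $m-\mathsf g=q-1$, these identities give the stated formula.

\emph{Step 4.} On $B'|_\bP$ we have $\theta=\phi\psi$. This gives the symbol of $A(\tau)$.

At $\hbar=0$, the map $t_\tau$ fixes $\theta$ and acts on $C$ by the inclusion $L\to L(\tau)$. Under the duality in Step 2, it induces
\[
\langle\sN(-\Sigma),L\rangle\otimes\sN(-\Sigma)|_\tau\to
\langle\sN(-\Sigma),L\rangle\otimes\sN|_\tau.
\]
Over $\bP$, this is the evaluation map $\phi(\tau):\sO_\bP(-1)\to\sN|_\tau$. Translations respect the identification of $H^{\mathsf g}(\Pic^\ell,\sO)$ with $\lambda$. This gives the symbol of $\gamma(\tau)$.
\end{proof}

\subsection{Reconstructing the $D$-module}

The associated graded in Lemma \ref{l:higgs} has cohomology only in degrees $1-q$ and $0$. These degrees are not adjacent, so the spectral sequence degenerates. Put $N=H^{1-q}\LL(\sF)$, with induced filtration $N_{\le j}$. Then
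\[
\gr N=\sO(Q\times Q^\perp)\otimes\det Q^\vee,
\]
where $j$ is the degree in $\psi$.

\begin{lem}\label{l:delta}
There is an isomorphism of right $W$-modules $N\simeq\delta_Q$.
\end{lem}

\begin{proof}
We first find the symbol of $\beta$. Multiplication by $\phi(\tau)$ is an injective map
\[
\gr N\otimes V^\vee\to\gr N\otimes\omega_E.
\]
Indeed, its determinant is $\Nm_E(\phi)$. As $\sN$ is globally generated, this polynomial is nonzero on every fiber over $S'$, so it is not a zero divisor.

By \eqref{eq:moment}, $\beta(\tau)\gamma(\tau)$ differs from $A(\tau)$ by a constant element of $\omega_E$. So for $v\in N_{\le j}$, the vector $v\beta(\tau)\gamma(\tau)$ has filtration degree at most $j+1$ and symbol $v\phi(\tau)\psi(\tau)$. Injectivity now shows that $\beta(\tau)$ has filtration degree at most one, with symbol $\psi(\tau)$.

Let $v$ be a local generator of $\det Q^\vee\subset N_{\le0}$. It has $\ell=-q$, the largest value of $\ell$ occurring in $N_{\le0}$. For $\eta\in Q^\perp$, the symbol of $\gamma_\eta$ vanishes, so $v\gamma_\eta=0$. For $w\in Q$, the symbol of $\beta_w$ vanishes, so $v\beta_w\in N_{\le0}$. But this vector has $\ell=1-q$, and hence is zero.

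We obtain a map $\delta_Q\to N$, compatible with the order filtration on the source. By the calculation of symbols, it is an isomorphism on associated graded modules.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:arrow}]
Consider a right $W$-module that is a direct sum of Euler eigenspaces with integer eigenvalues $\ell\ge0$. The operators $\gamma$ act locally nilpotently on it. By Kashiwara's lemma, it is $\delta_0$ tensored with its $\ell=0$ part.

This applies to each cohomology module of $\LL^\circ(\sF)$, since a nonzero section forces $\deg L\ge0$. In degree zero, such a section trivializes $L$ and determines $\nabla$, so the open locus is $S'$ as a derived stack. Thus $\LL^\circ(\sF)\simeq\delta_0$.

By Lemma \ref{l:higgs}, the same observation applies to $H^0\LL(\sF)$, whose $\ell=0$ part is a line bundle. Locally on $S'$, write $\sN\simeq\sO(\Sigma)$ with $\Sigma$ effective. Then $\Nm_\Sigma(s)$ is a section of $\langle\sN,L\rangle$ that is invertible at $(\sO,d,1)$. Therefore the restriction map
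\[
H^0\LL(\sF)\to\LL^\circ(\sF)
\]
is a surjection of line bundles on the $\ell=0$ parts, and hence an isomorphism. By Lemma \ref{l:delta},
\[
\LL_c(\sF)[1]\simeq N[q]\simeq\delta_Q[q].
\]

It remains to show that the connecting map generates the last complex in \eqref{eq:ext}. Equivalently, we need $\Hom_W(\delta_0,\LL(\sF))=0$. This complex is the derived invariants of all the $\gamma$'s. By Proposition \ref{p:transition}, it equals
\[
\LL(\sF_{F-E,0})=\Gamma\big(\sZ_0(X),\langle\sN(-E),L\rangle\big).
\]
Scalar automorphisms of $L$ act on the line bundle with weight $m-\deg E<0$, and on $\Sym(C^\vee)$ with nonpositive weights. So the complex vanishes.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:global}]
An isomorphism of the two triangles is the same as an isomorphism of their first arrows. By Proposition \ref{p:arrow}, one exists on each $W(V_{F,E})\mod$ in our cofinal family.

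By \eqref{eq:ext}, the endomorphism complex of the arrow $\delta_0\to\delta_Q[q]$ is $R'\times_{R'}R'=R'$. So the isomorphisms form a discrete torsor under $(R')^\times$. Exactly one of them respects the trivializations on the vacuum. The space of normalized isomorphisms on $D^!(\fL\bA^1)$ is thus a limit of contractible spaces, and is contractible.

Base change and the unit functors preserve both triangles and both trivializations. By uniqueness, they preserve our isomorphism, with all higher coherences.

Finally, suppose that two trivialized bundles $\sM$ agree modulo a nilpotent ideal. The automorphic triangles are identified because they depend only on the relative de Rham prestack of $\Gamma(U,\sM)\subset K$. The spectral triangles are identified by the connection in $\sM$ on the kernel $\langle\sM,L\rangle$ of global class field theory \cite{La}, \cite[\S3]{BBE}. This connection is multiplicative in $(L,\nabla)$, so it is trivial at $(\sO,d)$. Both identifications therefore preserve the trivializations on the vacuum. By uniqueness, our isomorphism is horizontal.
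\end{proof}

\end{document}
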